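\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage{geometry}
\numberwithin{equation}{section}
\def\labelenumi{\theenumi}
\def\theenumi{(\alph{enumi})}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{point}[thm]{}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\BF}{\mathbb{F}}
\newcommand{\BG}{\mathbb{G}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fn}{\mathfrak{n}}
\newcommand{\tE}{\widetilde{\mathcal{E}}}
\newcommand{\olK}{\overline{K}}
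\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title{A Chebotar\"ev Density Theorem for Frobenius Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a smooth affine variety over a finite field, a formal lift over the integers of a local field, and a lift of Frobenius. An invertible matrix of meromorphic functions on the lift defines a linear difference equation, and a Frobenius matrix at almost every closed point. We prove a Chebotar\"ev theorem for these matrices themselves, rather than for their conjugacy classes. The density of the points at which a given polynomial relation holds equals the proportion of components of the difference Galois group on which it holds. We assume no connection and nothing about slopes or singularities, and the local field may have any characteristic. So the theorem applies to Dwork's $\sigma$-modules and to local shtukas. We then show that for a semi-simple convergent $F$-isocrystal, and for every lift of Frobenius, the difference Galois group is the whole monodromy group. The method also yields the density conjectures of Hartl and P\'al for all convergent $F$-isocrystals. Our main tool is that the absolute integral closure of a smooth algebra over a finite field is a projective module.
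\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Chebotar\"ev's theorem for a variety over $\BF_q$ concerns conjugacy classes, because an \'etale Frobenius element is only defined up to conjugation. Hartl and P\'al \cite{HP} conjectured a version in which the Galois group is replaced by the monodromy group of a convergent $F$-isocrystal. The $p$-adic theory, however, provides more than conjugacy classes. Once Frobenius has been lifted, each closed point has a Teichm\"uller lift, and the Frobenius at that point is an actual matrix. In this article we determine the algebraic relations which these matrices satisfy on sets of positive density. The answer does not involve a connection.

Let $K$ be a non-archimedean local field of any characteristic, with ring of integers $\CO$, uniformizer $\pi$ and residue field $\BF_q$. Let $U=\Spec R_0$ be smooth, geometrically irreducible and of positive dimension over $\BF_q$. Fix a $\pi$-adically complete flat $\CO$-algebra $R$ with $R/\pi R=R_0$, and an $\CO$-algebra endomorphism $\phi$ of $R$ lifting the $q$-th power map. Let $\CK$ be the fraction field of $R$, that is, the field of meromorphic functions on the affinoid with algebra $A=R[1/\pi]$. A closed point $x\in|U|$ of degree $d$ lifts uniquely to a Frobenius equivariant homomorphism $\hat x\colon R\to K_d$, where $K_d/K$ is unramified of degree $d$. An element of $\CK$ can be evaluated at $\hat x$ for \emph{almost all} $x$, by which we mean all $x$ outside a proper closed subset of $U$.

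A \emph{Frobenius module} over $\CK$ is a finite dimensional $\CK$-vector space $M$ with a $\phi$-semi-linear map $\Phi\colon M\to M$ whose image spans $M$. In a basis we have $\Phi(m)=B\phi(m)$, where $B\in\GL_n(\CK)$ is arbitrary. For almost all $x$ the \emph{Frobenius matrix}
\begin{equation}\label{EqFrob}
\Frob_x\;:=\;\bigl(B\cdot\phi(B)\cdots\phi^{d-1}(B)\bigr)(\hat x)\;\in\;\GL_n(K_d),\qquad d=\deg(x),
\end{equation}
is defined. A \emph{tensor construction} of $M$ is a finite direct sum of spaces $M^{\otimes a}\otimes(M^\vee)^{\otimes b}$. The \emph{difference Galois group} $\Gr(M)\subset\GL_{n,\CK}$ is the stabilizer of all $\Phi$-stable subspaces of all tensor constructions of $M$. Our main result is the following

\begin{thm}\label{ThmMain}
Let $M$ be a Frobenius module over $\CK$, and let $f\in\CK[X]$ be a polynomial in the entries of an $n\times n$ matrix $X$. Then the set of $x\in|U|$ with $f(\hat x,\Frob_x)=0$ has Dirichlet density
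\[
\frac{\#\{\text{geometric connected components of $\Gr(M)$ at all of whose points $f$ vanishes}\}}{\#\{\text{geometric connected components of $\Gr(M)$}\}}\,.
\]
\end{thm}

Here $f(\hat x,X)$ is obtained by evaluating the coefficients of $f$ at $\hat x$, and density is meant as in \cite{Serre63}. The matrix $B$ may have poles, its determinant may have zeros, and its Newton polygon may jump. So the theorem covers the $\sigma$-modules of Dwork and Wan \cite{Wan} with non-zero determinant, and modules of Breuil--Kisin type, whose Frobenius degenerates along a divisor. For $R=R_0[[\pi]]$ it covers local shtukas \cite{Hartl}. As a first application we obtain a $p$-adic analog of the Liv\v{s}ic theorem for matrix cocycles \cite{Kalinin}.

\begin{cor}\label{CorLivsic}
Let $K$ have characteristic zero and let $S\subset|U|$ have upper Dirichlet density one.
\begin{enumerate}
\item If $\Frob_x=1$ for all $x\in S$, then $B=g\,\phi(g)^{-1}$ for some $g\in\GL_n(\CK)$.
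\item Two semi-simple Frobenius modules over $\CK$ whose Frobenius matrices have the same trace for all $x\in S$ are isomorphic.
\end{enumerate}
\end{cor}

The difficulty in Theorem~\ref{ThmMain} is that $\Gr(M)$ depends on the whole affinoid, while the classical Chebotar\"ev theorem only sees the locus where $B$ is regular and the slopes are constant. The next theorem compares the two. Let $\CE$ be the $\pi$-adic completion of $\CK$. Then $M_\CE:=M\otimes_\CK\CE$ has a slope filtration, and a difference Galois group $\Gr(M_\CE)\subset\Gr(M)\times_\CK\CE$.

\begin{thm}\label{ThmStabilizer}
The group $\Gr(M_\CE)$ has the same geometric points as the stabilizer of the slope filtration in $\Gr(M)\times_\CK\CE$.
\end{thm}

Now let $K$ have characteristic zero. A convergent $F$-isocrystal $\CF$ on $U$ gives a Frobenius module $M$ with a connection $\nabla$. Its monodromy group $\Gr(\CF/U)$ is defined by the subspaces which are stable under both $\Phi$ and $\nabla$, so it could be larger than $\Gr(M)$. In the semi-simple case it is not.

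\begin{thm}\label{ThmRigid}
Let $\CF$ be a semi-simple convergent $F$-isocrystal on $U$, and let $M$ be its Frobenius module with respect to any lift $(R,\phi)$. Then every $\Phi$-stable subspace of a tensor construction of $M$ is stable under $\nabla$. In particular, Theorem~\ref{ThmMain} holds with the full monodromy group of $\CF$ in place of $\Gr(M)$, and every $\Phi$-equivariant linear map between semi-simple convergent $F$-isocrystals is horizontal.
\end{thm}

\begin{example}
(a) Let $q=p$ be odd, let $\CF$ be the first crystalline cohomology of the Legendre family over $U=\mathbb{A}^1\smallsetminus\{0,1\}$, and let $\phi(t)=t^p$. The monodromy group contains a Borel subgroup of $\GL_2$ by \cite{DAddezio}, and $\CF$ is irreducible because its Newton polygon is not constant. So the group is $\GL_2$. Therefore a non-zero polynomial in the four entries of Dwork's Frobenius matrix at a root of unity $\zeta$, with coefficients meromorphic in $\zeta$, vanishes only on a set of density zero.

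(b) Theorem~\ref{ThmRigid} needs semi-simplicity. On $\BG_m$ with $\phi(t)=t^q$ let $\Phi e_1=e_1$, $\Phi e_2=qe_2$, $\nabla e_1=0$ and $\nabla e_2=e_1\otimes dt/t$. The line spanned by $e_2$ is stable under $\Phi$ but not under $\nabla$.
\end{example}

For conjugacy classes neither semi-simplicity nor affineness is needed. Let $\Frob_x(\CF)\subset\Gr(\CF/U)$ be the Frobenius conjugacy class at $x$, as in \cite[\S\,2]{HP}.

\begin{thm}\label{ThmClasses}
Let $U$ be any smooth, geometrically irreducible, quasi-compact scheme of positive dimension over $\BF_q$, and let $\CF$ be a convergent $F$-isocrystal on $U$ with coefficients in $\olK$. Let $C\subset\Gr(\CF/U)$ be closed and stable under conjugation. Then the set of $x\in|U|$ with $\Frob_x(\CF)\subset C$ has Dirichlet density equal to the proportion of connected components of $\Gr(\CF/U)$ contained in $C$.
\end{thm}

Thus the closure of the Frobenius classes at a set of positive upper density contains a connected component, and it is the whole group if the upper density is one. These are Conjectures 1.2 and 1.1 of \cite{HP}.

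\begin{point}{\bfseries About the proofs.}
Let $R_0^+$ be the integral closure of $R_0$ in an algebraic closure $\bar\kappa$ of its fraction field $\kappa$. Over the Witt vectors of $\bar\kappa$ the module $M$ has a basis of eigenvectors. We show that those of the \emph{highest} slope have, up to a scalar, coordinates in $W(R_0^+)$. Theorems of Hochster and Huneke, and of Blickle, Schwede and Tucker, imply that $R_0^+$ is a projective $R_0$-module. Hence $W(R_0^+)$ has many $R$-linear forms, and applying them to an eigenvector produces vectors defined over $\CK$. Theorem~\ref{ThmStabilizer} follows by comparing two orbit closures. The argument works in all dimensions at once and never restricts to curves. This matters, because $\phi$ need not preserve a lift of a given curve.

Theorem~\ref{ThmStabilizer} and the classical Chebotar\"ev theorem give density of conjugacy classes. To pass to matrices, we note that $\Phi$ preserves the relations satisfied by $\Frob_x$. Our results concern the Zariski-topology only and have no error term. When $K$ has positive characteristic they say nothing about non-reduced structure.
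\end{point}

\begin{point}{\bfseries Relation to earlier work.}
Hartl and P\'al prove their conjectures for direct sums of isoclinic $F$-isocrystals and for semi-simple overconvergent ones. For semi-simple convergent $F$-isocrystals they reduce them to a parabolicity conjecture which goes back to a question of Pink \cite[Theorems 1.5, 1.7, 1.8 and Conjecture 1.9]{HP}. Cadoret and Tamagawa removed the semi-simplicity hypotheses; see the account in \cite[1.13]{HP}. The plan of deducing density from parabolicity is taken from \cite{HP}.

For overconvergent $F$-isocrystals the analog of Theorem~\ref{ThmStabilizer} is D'Addezio's theorem \cite{DAddezio}; see \cite{DAddezioNotes} for a recent exposition. He derives it from a minimal slope property, building on Tsuzuki \cite{Tsuzuki}, and our Theorem~\ref{ThmDescent} is a statement of that kind. The idea of combining the good behavior of highest slope eigenvectors with linear disjointness is due to de Jong \cite{deJong}, and was developed by Kedlaya \cite{Kedlaya04}. These authors work with the bounded Robba ring at a point of a curve, where we use $W(R_0^+)$. The isoclinic case of Theorem~\ref{ThmStabilizer} is a relative of Kisin's full faithfulness theorem \cite[Proposition 2.1.12]{Kisin}. Finally, Di Vizio \cite{DiVizio} showed that the Galois group of a $q$-difference equation is generated by products similar to \eqref{EqFrob}, taken modulo varying primes.
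\end{point}

\begin{point}{\bfseries Outline.}
Section~\ref{SectPrelim} sets up the groups and expresses $\Frob_x$ through a Galois representation. Section~\ref{SectPlus} contains the commutative algebra and the descent theorem. Theorem~\ref{ThmStabilizer} is proved in Section~\ref{SectStab}, Theorem~\ref{ThmMain} and its corollary in Section~\ref{SectCheb}, and Theorems~\ref{ThmRigid} and \ref{ThmClasses} in Section~\ref{SectIsoc}.
\end{point}

\begin{notn}
For a perfect $\BF_q$-algebra $S$ let $W(S)$ be the $\pi$-adically complete flat $\CO$-algebra with reduction $S$. Its elements are uniquely of the form $\sum_{i\ge0}[c_i]\pi^i$. We call the $c_i\in S$ \emph{digits}. The Frobenius $\phi$ of $W(S)$ raises them to the $q$-th power. Every homomorphism of $\BF_q$-algebras $R_0\to S$ lifts uniquely to a $\phi$-equivariant map $R\to W(S)$. In this way
\[
\CK\;\subset\;\CE\;\subset\;\tE:=W(\bar\kappa)[1/\pi],
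\]
and in all three fields the elements fixed by $\phi$ form $K$. For an algebraic group $G$ we write $G^\circ$ for the identity component and $Z_G(\nu)$ for the centralizer of a cocharacter $\nu$. Components are always geometric connected components.
\end{notn}

\section{Preliminaries on Frobenius Modules}\label{SectPrelim}

\subsection{Slopes and Monodromy Groups}

The \emph{slopes} of a Frobenius module over $\CK$ or $\CE$ are those of its base change to $\tE$, normalized so that $\pi^\lambda\phi$ has slope $\lambda$. Passing from $K$ to $K'=K(\pi^{1/e})$ multiplies them by $e$ and does not change the Frobenius matrices. The formation of $\Gr(M)$ commutes with this extension, because for a tensor construction $T$ every $\Phi$-stable subspace of $T\otimes_KK'$ is a $\Phi$-stable subspace of $T^{\oplus e}$. So in proving the theorems we may and do assume that \emph{all slopes are integers}. We use three standard facts.

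\begin{itemize}
\item[(F1)] (Dieudonn\'e--Manin) Put $\omega(M)_\lambda=(M\otimes\tE)^{\Phi=\pi^\lambda}$ and $\omega(M)=\bigoplus_{\lambda\in\BZ}\omega(M)_\lambda$. Then $\omega(M)\otimes_K\tE=M\otimes\tE$. So $\omega$ is an exact faithful tensor functor to graded $K$-vector spaces.
\item[(F2)] A Frobenius module over $\CE$ has a unique increasing filtration by $\Phi$-stable subspaces whose $\lambda$-th graded piece has only the slope $\lambda$; see \cite[\S\,14.4]{KedlayaBook}.
\item[(F3)] A Frobenius module of slope zero over $\CE$ has a basis in which $B\in\GL_n(\CO_\CE)$. The functor $\omega$ is an equivalence from these modules to continuous $K$-linear representations of $\Aut(\bar\kappa/\kappa)$; see \cite[A.1.2]{Fontaine}, whose proof is the same for every $K$.
\end{itemize}

Fix a Frobenius module $M$ of dimension $n$ over $\CK$. Put $V=\omega(M)$, and let $\nu\colon\BG_m\to\GL(V)$ act on $V_\lambda$ with weight $\lambda$. Let $H\subset G\subset\GL(V)$ be the Tannakian groups, with respect to $\omega$, of the categories generated by $M_\CE$ and by $M$. Let $T$ be an object of the category generated by $M$. By Tannaka duality \cite[Theorem 2.11]{DM}, the $G$-stable subspaces of $\omega(T)$ correspond to the $\Phi$-stable subspaces of $T$, and the $H$-stable ones to the $\Phi$-stable subspaces of $T_\CE$. Hence (F1) identifies $G$ and $H$ with $\Gr(M)$ and $\Gr(M_\CE)$ after base change to $\tE$. By (F2) the group $H$ stabilizes the subspaces $V_{\le\lambda}$.

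Let $\rho\colon\Aut(\bar\kappa/\kappa)\to\GL(V)$ be the natural action, which is continuous by (F2) and (F3). Let $\Gamma$ be its image and $\overline\Gamma$ the Zariski-closure of $\Gamma$. Both $\Gamma$ and $\nu$ act by tensor automorphisms of $\omega$, and they commute. So
\[
L\;:=\;\overline\Gamma\cdot\nu(\BG_m)
\]
is a closed subgroup of $Z_H(\nu)$.

\begin{lemma}\label{LemmaLevi}
We have $Z_H(\nu)=L$.
\end{lemma}

\begin{proof}
The image of $H$ in $\GL(\gr V)=\GL(V)$ is the Tannakian group of $\gr M_\CE$. By (F3) this object generates a category of graded Galois representations, so that image is $L$. The map $H\to\GL(\gr V)$ restricts to the inclusion on $Z_H(\nu)$.
\end{proof}

\subsection{The Period Matrix}

For $h\in R\smallsetminus\pi R$ put $S_h=R_0^+[1/h]$ and $\CB_h=W(S_h)[1/\pi]\subset\tE$.

\begin{prop}\label{PropPeriod}
There are a basis of $M$, an $h\in R\smallsetminus\pi R$ and a $Y\in\GL_n(W(S_h))$ such that the columns of $Y$ form a graded basis of $V$. If we use this basis to identify $V$ with $K^n$, then
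\begin{equation}\label{EqPeriod}
B\,\phi(Y)\;=\;Y\,\nu(\pi)\,.
\end{equation}
\end{prop}

\begin{proof}
By (F2) and (F3) there is a basis of $M_\CE$ in which $B=B_0\,\nu(\pi)$, where $B_0$ is block triangular and its diagonal blocks are invertible over $\CO_\CE$. Multiply the basis vectors of slope $\lambda$ by $\pi^{N\lambda}$ for a large $N$. Then $B_0$ is integral and block diagonal modulo $\pi$. This remains true for any sufficiently close basis, so we can take the basis in $M$. Choose $h$ with $B_0\in\GL_n(R[1/h])$.

Every finite \'etale covering of $\Spec S_h$ splits. So by Lang's theorem a block diagonal change of basis over $W(S_h)$ makes $B_0\equiv1$ modulo $\pi$. Suppose that $B_0=1+D$ with $D\equiv0$ modulo $\pi^m$ and $m\ge1$. Put $\psi(X)=\nu(\pi)\phi(X)\nu(\pi)^{-1}$. The equation $X-\psi(X)=D$ consists of scalar equations $y-\pi^k\phi(y)=c$. For $k>0$ a solution is $\sum_{j\ge0}\pi^{kj}\phi^j(c)$, and for $k<0$ a solution is $-\sum_{j\ge1}\pi^{-kj}\phi^{-j}(c)$. For $k=0$ one solves successive Artin--Schreier equations in $S_h$. So there is a solution $X\equiv0$ modulo $\pi^m$, and then also $\psi(X)\equiv0$ modulo $\pi^m$. The change of basis $1+X$ replaces $B_0$ by
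\[
(1+X)^{-1}(1+D)(1+\psi(X))\;\equiv\;1\pmod{\pi^{2m}}.
\]
The product of all these changes of basis converges to the required $Y$.
\end{proof}

A change of basis $g\in\GL_n(\CK)$ conjugates $\Frob_x$ by $g(\hat x)$. So Theorem~\ref{ThmMain} does not depend on the basis, and we keep the one just chosen. We may replace $h$ by a multiple at any time.

Let $x\in|U|$ have degree $d$ and satisfy $h(x)\ne0$. Choose a point $\bar x\colon S_h\to\overline\BF_q$ above $x$, and $\sigma_x\in\Aut(\bar\kappa/\kappa)$ with $\bar x(\sigma_xs)=\bar x(s)^{q^d}$ for all $s\in S_h$. The induced map $\CB_h\to W(\overline\BF_q)[1/\pi]$ extends $\hat x$. We put
\[
\gamma_x:=\rho(\sigma_x)^{-1}\in\Gamma\qquad\text{and}\qquad l_x:=\nu(\pi)^d\,\gamma_x\in L(K)\,.
\]
From $\sigma_x(Y)=Y\rho(\sigma_x)$ we get $\phi^d(Y)(\bar x)=Y(\bar x)\rho(\sigma_x)$. Iterating \eqref{EqPeriod} therefore gives
\begin{equation}\label{EqFrobConj}
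\Frob_x\;=\;Y(\bar x)\;l_x\;Y(\bar x)^{-1}.
\end{equation}

\section{Absolute Integral Closures and the Highest Slope}\label{SectPlus}

\subsection{Linear Forms on $W(R_0^+)$}

We quote three results from commutative algebra.

\begin{itemize}
\item[(C1)] The absolute integral closure of an excellent regular domain of characteristic $p$ is flat over that domain (Hochster and Huneke \cite{HH}).
\item[(C2)] Let $S$ be a domain of finite type over $\BF_q$, with canonical module $\omega_S$. As $S'$ runs through the finite domain extensions of $S$, the images of the trace maps $\omega_{S'}\to\omega_S$ have a smallest member, namely the parameter test module (Blickle, Schwede and Tucker \cite[\S\,2 and Theorem 3.2]{BST}).
\item[(C3)] Suppose that a countably generated module is a filtered colimit of finite free modules whose duals satisfy the Mittag-Leffler condition. Then it is projective (Raynaud and Gruson \cite[Seconde partie, \S\S\,2.1, 2.2]{RG}).
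\end{itemize}

\begin{prop}\label{PropProjective}
The $R_0$-module $R_0^+$ is projective.
\end{prop}

\begin{proof}
The ring $R_0^+$ is countable, so it is an increasing union of finite $R_0$-algebras $S_i$. We have $\omega_{S_i}=\Hom_{R_0}(S_i,\omega_{R_0})$, the trace maps are given by restriction, and $\omega_{R_0}$ is invertible. So by (C2) the inverse system $\Hom_{R_0}(S_i,R_0)$ satisfies the Mittag-Leffler condition. By (C1) and Lazard's theorem, $R_0^+$ is also a filtered colimit of finite free modules. Two filtered systems of finitely presented modules with the same colimit are ind-isomorphic. Hence their duals are pro-isomorphic, and the duals of the free modules satisfy the Mittag-Leffler condition as well. Now apply (C3).
\end{proof}

\begin{prop}\label{PropDisjoint}
Let $T$ be a finite dimensional $\CK$-vector space and let $N\subset T_\CE$ be an $\CE$-subspace. Let $v=\sum_it_i\otimes w_i$ be a finite sum with $t_i\in T$ and $w_i\in W(R_0^+)$. If $v$ lies in $N\otimes_\CE\tE$, then it lies in $(N\cap T)\otimes_\CK\tE$.
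\end{prop}

\begin{proof}
Write $W=W(R_0^+)$. Since $R$ and $W$ are $\CO$-flat, the local flatness criterion shows that $W/\pi^m$ is flat over $R/\pi^m$. Its reduction modulo the nilpotent element $\pi$ is projective by Proposition~\ref{PropProjective}, so $W/\pi^m$ is projective. Therefore every $R_0$-linear form $R_0^+\to R_0$ lifts step by step to an $R$-linear form $\lambda\colon W\to R$. A non-zero element of $W$ is a power of $\pi$ times an element with non-zero reduction, and linear forms separate the elements of a projective module. So the $R$-linear forms $\lambda$ separate the elements of $W$.

Because $R_0^+\otimes_{R_0}\kappa=\bar\kappa$, the ring $W(\bar\kappa)$ is the $\pi$-adic completion of $W\otimes_RR_{(\pi)}$. Hence each $\lambda$ extends to an $\CE$-linear form $\tE\to\CE$. Applying it to $v$ we get
\[
\textstyle\sum_i\lambda(w_i)\,t_i\;\in\;N.
\]
We may assume that $w_1,\ldots,w_r$ are linearly independent over $\CK$. Then the vectors $(\lambda(w_i))_i$ span $\CK^r$. Otherwise there would be $a_i\in R$, not all zero, such that every $\lambda$ kills $\sum a_iw_i$. It follows that all $t_i$ lie in $N$.
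\end{proof}

\subsection{Eigenvectors of Highest Slope}

\begin{prop}\label{PropIntegral}
Let $T$ be a Frobenius module over $\CK$ with highest slope $m$, and let $v\in\omega(T)_m$. Then there is a $u\in\tE^\times$ such that $uv$ has coordinates in $W(R_0^+)$ with respect to a suitable basis of $T$.
\end{prop}

\begin{proof}
After dividing $\Phi$ by $\pi^m$ we have $m=0$, and the slopes of $T^\vee$ are non-negative. By (F1) the powers of $\Phi$ on $T^\vee_\CE$ are uniformly bounded. So the images of any lattice under all these powers generate a $\Phi$-stable $\CO_\CE$-lattice. As $\CK$ is dense in $\CE$, this lattice has a basis $(\xi_i)$ contained in $T^\vee$. Then $\Phi\xi_i=\sum_jc_{ij}\xi_j$ with $c_{ij}\in R_{(\pi)}$.

Choose $a\in R\smallsetminus\pi R$ with $ac_{ij}\in R$ for all $i,j$, and by (F1) choose $u\in\tE^\times$ with $\phi(u)=au$. After multiplying $u$ by a power of $\pi$, the elements $w_i=u\,\xi_i(v)$ lie in $W(\bar\kappa)$. Since $\Phi v=v$, they satisfy
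\[
\textstyle\phi(w_i)\;=\;\sum_jac_{ij}\,w_j\,.
\]
So the $R$-module which they generate is stable under $\phi$.

Fix $k\ge1$. Choose $b\in R_0\smallsetminus\{0\}$ which multiplies the first $k$ digits of every $w_i$ into $R_0^+$. Then the elements $[b]w_i$ lie in the $R$-module $W(R_0^+)+\pi^kW(\bar\kappa)$, and hence so do all $[b]\phi^j(w_i)$. This means that $b\,c^{q^j}\in R_0^+$ for all $j$, whenever $c$ is one of the first $k$ digits of some $w_i$. So $c$ has non-negative valuation at every height one prime of the normalization of $R_0$ in $\kappa(c)$. Therefore $c\in R_0^+$.
\end{proof}

\begin{thm}\label{ThmDescent}
Let $T$ be a Frobenius module over $\CK$ with highest slope $m$, and let $N\subset T_\CE$ be a $\Phi$-stable subspace. Then $N\cap T$ is $\Phi$-stable and $\omega(N\cap T)_m=\omega(N)_m$.
\end{thm}

\begin{proof}
The first assertion is clear. Let $v\in\omega(N)_m$. By Propositions~\ref{PropIntegral} and \ref{PropDisjoint} a non-zero multiple of $v$ lies in $(N\cap T)\otimes_\CK\tE$. So $v$ lies there too, and being an eigenvector it belongs to $\omega(N\cap T)_m$.
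\end{proof}

\section{The Stabilizer of the Slope Filtration}\label{SectStab}

We isolate the group theory, because it will be used again for $F$-isocrystals.

\begin{prop}\label{PropCriterion}
Let $V$ be a finite dimensional graded $K$-vector space with grading cocharacter $\nu$. Let $H\subset G\subset\GL(V)$ be closed subgroup schemes such that $H$ contains $\nu(\BG_m)$ and stabilizes all $V_{\le\lambda}$. Assume the following.
\begin{itemize}
\item[$(*)$] If $E$ is a representation of $G$ and $v\in E$ is a vector of the highest $\nu$-weight occurring in $E$, then the $H$-subrepresentation generated by $v$ is $G$-stable.
\end{itemize}
Then $H(\olK)$ is the stabilizer of the filtration $(V_{\le\lambda})$ in $G(\olK)$. Moreover, $Z_H(\nu)$ and $Z_G(\nu)$ have the same $\olK$-points, and they meet every component of $G$.
\end{prop}

\begin{proof}
Let $e_1,\ldots,e_n$ be a basis of $V$ with $e_i$ of weight $\lambda_i$. Put
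\[
v_i\;=\;e_i\wedge\bigwedge_{\lambda_j>\lambda_i}e_j\,,
\]
and let $E_i$ be the exterior power of $V$ containing $v_i$. The weight $m_i$ of $v_i$ is the highest weight of $E_i$. Let $v=(v_i)\in\bigoplus_iE_i$. If $g\in\GL(V)(\olK)$ fixes $v$, then descending induction on $\lambda_i$ shows that
\begin{equation}\label{EqStab}
ge_i\;\equiv\;e_i\pmod{V_{>\lambda_i}\otimes\olK}\qquad\text{for all }i.
\end{equation}

\medskip\noindent
{\itshape Claim.} The orbits $H(\olK)v$ and $G(\olK)v$ have the same closure.

\medskip\noindent
Let $f$ be a polynomial over $\olK$ which vanishes on $H(\olK)v$. Give the coordinates of $E_i$ the degree $m_i$, and let $f=\sum_mf_m$ be the decomposition by degree. We have $f(h\nu(z)v)=\sum_mz^mf_m(hv)$, so every $f_m$ vanishes on $H(\olK)v$. Thus we may assume that $f$ is homogeneous. After replacing $f$ by a power, the function $h\mapsto f(hv)$ is zero on the scheme $H_{\olK}$. Let $m$ be the degree of $f$. We can write $f=\ell\circ\iota$, where $\ell$ is a linear form and $\iota$ is the equivariant map
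\[
\textstyle\iota\colon\;\bigoplus_iE_i\longrightarrow E:=\bigoplus_a\bigotimes_iE_i^{\otimes a_i},\qquad(y_i)\longmapsto\bigl(\bigotimes_iy_i^{\otimes a_i}\bigr)_a\,.
\]
Here $a$ runs through finitely many tuples with $\sum a_im_i=m$. The vector $\iota(v)$ has weight $m$, which is the highest weight of $E$. The form $\ell$ kills the $H$-subrepresentation generated by $\iota(v)$. By $(*)$ it kills $\iota(gv)$ for every $g\in G(\olK)$. This proves the claim.

\medskip
In the rest of the proof we identify groups with their $\olK$-points. Let $P\subset G$ be the stabilizer of the filtration. By \eqref{EqStab} the map $g\mapsto gv$ is injective on $P$. So for every $g\in P$ the orbit $Hgv$ has dimension $\dim H$. By the claim it lies in $\overline{Hv}$, and $\overline{Hv}\smallsetminus Hv$ has smaller dimension. Hence $gv\in Hv$, and $g\in H$. This shows $H=P$, and in particular $Z_G(\nu)=Z_H(\nu)$.

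If $g\in G$ fixes $v$, then $\nu(z)g\nu(z)^{-1}$ tends to $1$ for $z\to0$ by \eqref{EqStab}, so $g\in G^\circ$. Thus the $G^\circ$-orbits in $Gv$, which are open in $Gv$, correspond bijectively to the components of $G$. By the claim $H$ meets every component. For $h\in H$ the limit of $\nu(z)^{-1}h\nu(z)$ for $z\to0$ exists, centralizes $\nu$, and lies in the same component as $h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmStabilizer}]
We check $(*)$ for the groups $H\subset G$ of Section~\ref{SectPrelim}. Write $E=\omega(T)$. The $H$-subrepresentation generated by $v$ is $\omega(N)$ for a $\Phi$-stable $N\subset T_\CE$. By Theorem~\ref{ThmDescent} the $G$-stable subspace $\omega(N\cap T)\subset\omega(N)$ contains $v$. So it equals $\omega(N)$.
\end{proof}

With Lemma~\ref{LemmaLevi} we obtain the form in which the theorem will be applied.

\begin{cor}\label{CorLevi}
The groups $L$ and $Z_G(\nu)$ have the same $\olK$-points, and $\Gamma$ meets every component of $G$. \qed
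\end{cor}

\begin{rem}
The stabilizer need not be parabolic. Let $R=\CO\langle t\rangle$, $\phi(t)=t^q$ and $B=\left(\begin{smallmatrix}\pi&1/t\\0&1\end{smallmatrix}\right)$. This extension splits over a field exactly when $u-\pi\phi(u)=1/t$ is solvable there. A solution in $\CE$ is $\sum_{j\ge0}\pi^jt^{-q^j}$. There is none in $\CK$, as one sees from the pole order at $t=0$. So $H=\BG_m$ and $G=\BG_m\ltimes\BG_a$. Here the conjugacy class of $\Frob_x$ depends only on $\deg(x)$, and yet the matrices are dense in a two-dimensional group by Theorem~\ref{ThmMain}.
\end{rem}

\section{Chebotar\"ev for Frobenius Modules}\label{SectCheb}

\subsection{Conjugacy Classes}

The next proposition is stated for a group $G'$ which may be larger than $G$. Its case $G'=L$ corresponds to \cite[Theorem 1.5]{HP}.

\begin{prop}\label{PropClasses}
Let $G'\subset\GL(V)_{\olK}$ be a reduced closed subgroup containing $L$. Assume that $Z_{G'}(\nu)=L$ on $\olK$-points, and that $L$ meets every component of $G'$. Let $C\subset G'$ be closed and stable under conjugation. Then the set of $x$ with $l_x\in C$ has Dirichlet density equal to the proportion of components of $G'$ contained in $C$.
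\end{prop}

\begin{proof}
{\bfseries Step 1.} Let $L_1$ be a component of $L$, and let $G_1$ be the component of $G'$ containing it. We show that $L_1\subset C$ implies $G_1\subset C$. Let $\Fg=\bigoplus_k\Fg_k$ be the Lie algebra of $G'$, graded by $\nu$. Consider the map
\[
(G')^\circ\times L_1\longrightarrow G_1,\qquad(g,l)\longmapsto glg^{-1}.
\]
After translation, the image of its differential at $(1,l)$ is $(\Ad(l^{-1})-1)\Fg+\Fg_0$. Take $l=l_0\nu(z)$ with $l_0\in L_1$. On $\Fg_k$ we have $\Ad(l^{-1})=z^{-k}\Ad(l_0^{-1})$. For $k\ne0$ and general $z$ this does not have the eigenvalue $1$. So the differential is surjective and the map is dominant, which proves the assertion.

\medskip\noindent
{\bfseries Step 2.} Let $\mu$ be the Haar probability measure on $\Gamma$. We recall why a Zariski-closed subset of $\overline\Gamma$ of dimension less than $\dim\overline\Gamma$ meets $\Gamma$ in a null set. Let $Z\subset\overline\Gamma$ be irreducible, closed and of minimal dimension with $\mu(Z\cap\Gamma)>0$. Two distinct $\Gamma$-translates of $Z$ meet in a null set, so there are only finitely many translates. They cover $\Gamma$, and hence $\overline\Gamma$. So $\dim Z=\dim\overline\Gamma$.

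\medskip\noindent
{\bfseries Step 3.} Call $x$ \emph{exceptional} if $l_x\in C$, but the component of $G'$ containing $l_x$ is not contained in $C$. We show that the exceptional points have density zero.

For each component $L_1\not\subset C$ of $L$ choose a polynomial $f$ which vanishes on $C$ but not on $L_1$. Expand $f(\nu(z)g)=\sum_jz^jf_j(g)$, and let $f_{L_1}$ be the $f_j$ of smallest index which does not vanish on $L_1$. Since $\Gamma$ is compact, there is a constant $c$ such that for all $d\ge1$ and $\gamma\in\Gamma\cap L_1$
\begin{equation}\label{EqLeading}
\nu(\pi)^d\gamma\in C\quad\Longrightarrow\quad|f_{L_1}(\gamma)|\le c\,|\pi|^d.
\end{equation}
The zero locus of $f_{L_1}$ is stable under multiplication by $\nu(\BG_m)$. Moreover, $L_1$ is the product of $\nu(\BG_m)$ with any component of $\overline\Gamma$ contained in $L_1$. So $f_{L_1}$ vanishes on no such component. By Step~2 the compact set
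\[
\Sigma\;=\;\bigcup_{L_1\not\subset C}\{\gamma\in\Gamma\cap L_1\colon f_{L_1}(\gamma)=0\}
\]
has measure zero.

Let $\Gamma'\subset\Gamma$ be an open normal subgroup. On the compact set $(\Gamma\cap L_1)\smallsetminus\Sigma\Gamma'$ the function $|f_{L_1}|$ has a positive lower bound. Let $x$ be exceptional of degree $d$, and let $\gamma$ be a $\Gamma$-conjugate of $\gamma_x$. Then $\nu(\pi)^d\gamma\in C$, and by Step~1 the component of $L$ containing $\gamma$ is not contained in $C$. If $d$ is large, \eqref{EqLeading} forces $\gamma\in\Sigma\Gamma'$. By the classical Chebotar\"ev theorem \cite[Theorem 7]{Serre63} for $\Gamma/\Gamma'$, the exceptional points have upper density at most $\mu(\Sigma\Gamma')$. This tends to zero as $\Gamma'$ shrinks.

\medskip\noindent
{\bfseries Step 4.} The elements $l_x$ and $\gamma_x$ lie in the same component of $G'$, and $\Gamma$ maps onto $G'/(G')^\circ$. So the proposition follows from Step~3 and the classical Chebotar\"ev theorem for this finite quotient.
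\end{proof}

\subsection{From Classes to Matrices}

\begin{proof}[Proof of Theorem~\ref{ThmMain}]
We may assume $f\ne0$. The polynomial functions on $\End(M)$ of degree at most $\deg f$ form an object $T$ of the category generated by $M$. Its Frobenius is
\[
(\Phi f)(X)\;=\;f^\phi(B^{-1}XB),
\]
where $f^\phi$ arises by applying $\phi$ to the coefficients. The space $\omega(T)$ consists of the polynomials $f'(Y^{-1}XY)$ with $f'\in K[X]$ of degree at most $\deg f$, and $G$ acts on the $f'$ by conjugating the variable.

By \eqref{EqFrob} we have $B(\hat x)^{-1}\Frob_xB(\hat x)=\phi(\Frob_x)$, where on the right $\phi$ is the Frobenius of $K_d$. Hence
\begin{equation}\label{EqPhiRel}
(\Phi f)(\hat x,\Frob_x)\;=\;\phi\bigl(f(\hat x,\Frob_x)\bigr).
\end{equation}
Let $N\subset T$ be the smallest $\Phi$-stable subspace containing $f$. It has a basis of the form $f_j=\Phi^jf$ for $0\le j<r$. Let $f'_1,\ldots,f'_r\in K[X]$ correspond to a basis of $\omega(N)$, and let $C\subset G(\olK)$ be their common zero locus. As $\omega(N)$ is $G$-stable, $C$ is stable under conjugation. There is a matrix $(c_{ji})\in\GL_r(\tE)$ with
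\begin{equation}\label{EqBases}
\textstyle f_j(YXY^{-1})\;=\;\sum_ic_{ji}\,f'_i(X)\,.
\end{equation}

After replacing $h$ by a multiple, the left hand sides have coefficients in $\CB_h$. Since the $f'_i$ are linearly independent and defined over $K$, all $c_{ji}$ lie in $\CB_h$. For almost all $x$ the polynomials $f_j(\hat x,X)$ are linearly independent, and then $(c_{ji}(\bar x))$ is invertible. For these $x$, equations \eqref{EqPhiRel}, \eqref{EqFrobConj} and \eqref{EqBases} give
\[
f(\hat x,\Frob_x)=0\quad\Longleftrightarrow\quad f_j(\hat x,\Frob_x)=0\text{ for all }j\quad\Longleftrightarrow\quad l_x\in C.
\]
Proper closed subsets of $U$ have density zero. By Corollary~\ref{CorLevi}, Proposition~\ref{PropClasses} applies to the reduced subgroup of $G_{\olK}$. So the density in the theorem is the proportion of components of $G$ contained in $C$.

It remains to show that a component $G_1$ of $G$ lies in $C$ if and only if $f$ vanishes on the component $YG_1Y^{-1}$ of $\Gr(M)$. By \eqref{EqBases} the first condition means that all $\Phi^jf$ vanish on $YG_1Y^{-1}$. By Corollary~\ref{CorLevi} the component $G_1$ has a $K$-rational point, so it is defined over $K$. By \eqref{EqPeriod}, the operator $\Phi$ induces a ring automorphism of $\tE\otimes_KK[G_1]$, given by $\phi$ on the first factor and by conjugation with $\nu(\pi)$ on the second. So if $f(YXY^{-1})$ is nilpotent in this ring, then so is $(\Phi^jf)(YXY^{-1})$ for every $j$. This finishes the proof.
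\end{proof}

\begin{proof}[Proof of Corollary~\ref{CorLivsic}]
Homomorphisms of Frobenius modules commute with the extension $K'/K$ of Section~\ref{SectPrelim}, and $K$ is infinite. So it suffices to find the required isomorphisms after that extension, which preserves semi-simplicity. In characteristic zero all our groups are reduced. In (a), Theorem~\ref{ThmMain} applied to the entries of $X-1$ shows that $G$ is trivial. So $M$ has a basis fixed by $\Phi$. In (b), we apply the theorem to the direct sum of the two modules and to the difference of the two traces. We obtain two semi-simple representations of $G$ with the same character, and these are isomorphic.
\end{proof}

\section{Chebotar\"ev for Convergent $F$-Isocrystals}\label{SectIsoc}

In this section $K$ has characteristic zero. On an affine $U$ with a lift $(R,\phi)$, a convergent $F$-isocrystal is a finite projective $A$-module $\CT$ with an integrable connection and a horizontal isomorphism $\phi^*\CT\to\CT$; see \cite[\S\,2]{KedlayaNotes}. Finite $A$-modules with connection are projective. Hence a subspace of $\CT\otimes_A\CK$ which is stable under $\Phi$ and $\nabla$ meets $\CT$ in a sub-$F$-isocrystal.

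\subsection{Density of the Frobenius Classes}

Let $U$ be as in Theorem~\ref{ThmClasses}, and let $\CF$ be a convergent $F$-isocrystal on $U$ with coefficients in $K$. We enlarge $K$ so that its generic slopes are integers. Cover $U$ by finitely many non-empty affine opens $U_i$. Choose a non-empty affine open $U'\subset\bigcap_iU_i$ on which $\CF$ has a slope filtration; see \cite{Katz79} and \cite[\S\,4]{KedlayaNotes}. Fix a lift of $U'$ and of its Frobenius, and form $\omega$, $V$, $\nu$, $L$ and $l_x$ for the Frobenius module of $\CF|_{U'}$. Let $H^\nabla\subset G^\nabla\subset\GL(V)$ be the Tannakian groups, with respect to $\omega$, of the categories of $F$-isocrystals generated by $\CF|_{U'}$ and by $\CF$. Then $G^\nabla_{\olK}$ is isomorphic to $\Gr(\CF/U)$, canonically up to inner automorphisms.

\begin{prop}\label{PropNabla}
The group $H^\nabla$ is the stabilizer of the slope filtration in $G^\nabla$. Moreover, $Z_{G^\nabla}(\nu)=L$, and this group meets every component of $G^\nabla$.
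\end{prop}

\begin{proof}
We verify condition $(*)$ of Proposition~\ref{PropCriterion}. Let $\CT$ lie in the category generated by $\CF$, let $m$ be its highest generic slope, and let $v\in\omega(\CT)_m$. Let $\CN\subset\CT|_{U'}$ be the smallest subobject with $v\in\omega(\CN)$. We must extend $\CN$ to $U$.

Choose a lift of $U_i$ and of its Frobenius, with fields $\CK_i\subset\CE_i$, and let $T_i$ be the Frobenius module of $\CT|_{U_i}$. Then $\CN$ defines a subspace $N_i\subset T_i\otimes\CE_i$ stable under $\Phi$ and $\nabla$. The intersection $N_i\cap T_i$ defines a subobject $\CN_i\subset\CT|_{U_i}$ with $\CN_i|_{U'}\subset\CN$. By Theorem~\ref{ThmDescent} the slope $m$ has the same multiplicity in $\CN_i|_{U'}$ as in $\CN$. So $v\in\omega(\CN_i|_{U'})$, and $\CN_i|_{U'}=\CN$ by minimality. Subobjects which agree on a dense open subset are equal. Therefore the $\CN_i$ glue, and $(*)$ holds.

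Finally, $Z_{H^\nabla}(\nu)=L$ follows as in Lemma~\ref{LemmaLevi}. In place of (F3) one uses Crew's equivalence \cite[Theorem 2.1]{Crew} between unit-root $F$-isocrystals on $U'$ and continuous representations of its \'etale fundamental group.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmClasses}]
An $F$-isocrystal with coefficients in $\olK$ is a direct summand of $\CF_0\otimes_K\olK$ for some $\CF_0$ with coefficients in $K$. Its monodromy group is then a quotient of that of $\CF_0$, compatibly with Frobenius classes. Replacing $C$ by its preimage does not change the proportion in the theorem. So we may assume that $\CF$ is as above.

Let $A$ belong to the lift of $U'$. We choose $h$ so that the basis from Proposition~\ref{PropPeriod} is a basis of $\CF|_{U'}$ over $A[1/h]$. Let $\CN$ be a subobject of a tensor construction of $\CF|_{U'}$. Then $\CN\otimes_A\CB_h$ and $\omega(\CN)\otimes_K\CB_h$ are direct summands of the same free $\CB_h$-module. They have the same span over $\tE$, so they coincide. Consequently $Y(\bar x)$ defines an isomorphism between $\omega$ and the fiber functor at $x$, over $W(\overline\BF_q)[1/\pi]$. By \eqref{EqFrobConj} the class $\Frob_x(\CF)$ corresponds to the class of $l_x$, for all $x\in|U'|$ with $h(x)\ne0$. Now Propositions~\ref{PropNabla} and \ref{PropClasses} prove the theorem.
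\end{proof}

\subsection{Frobenius Determines the Connection}

\begin{proof}[Proof of Theorem~\ref{ThmRigid}]
Now $U$ is affine with a given lift. We give $U'$ the induced lift, so that $U$ and $U'$ share the field $\CE$ and the functor $\omega$. Then $L\subset G\subset G^\nabla$, and $(G^\nabla)^\circ$ is reductive because $\CF$ is semi-simple. We must show $G=G^\nabla$. The assertion about linear maps then follows by considering their graphs.

Let $\Fg\subset\Fg^\nabla$ be the Lie algebras, graded by $\nu$. By Proposition~\ref{PropNabla} they agree in weight zero, and $G$ meets every component of $G^\nabla$. So it suffices to prove $\Fg=\Fg^\nabla$.

\medskip\noindent
{\bfseries Step 1.} We show that $\Fg_{>0}=\Fg^\nabla_{>0}$. Consider the line $\ell=\bigotimes_\lambda\det V_{\le\lambda}$, where $\lambda$ runs through the slopes. It lies in $\omega(T)$ for a tensor product $T$ of exterior powers of $M$. Its stabilizer in $\GL(V)$ is the stabilizer of the slope filtration. It corresponds to a line $\ell_\CE\subset T_\CE$ which is stable under $\Phi$ and $\nabla$.

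Let $N_j\subset(T^{\otimes j})^\vee$ be the $\CK$-subspace of linear forms which kill $\ell_\CE^{\otimes j}$. It is stable under $\Phi$, so $\omega(N_j)$ is the largest $G$-stable space of linear forms killing $\ell^{\otimes j}$. It is also stable under $\nabla$, so $\omega(N_j)$ is $G^\nabla$-stable. Hence every homogeneous polynomial which vanishes on $G\ell$ vanishes on $G^\nabla\ell$. The two orbits in projective space therefore have the same dimension. Their dimensions are $\dim\Fg_{>0}$ and $\dim\Fg^\nabla_{>0}$.

\medskip\noindent
{\bfseries Step 2.} We now have $\Fg\supset\Fg^\nabla_{\ge0}$, so $G^\circ$ is a parabolic subgroup of $(G^\nabla)^\circ$. Let $\Fn$ be the Lie algebra of its unipotent radical. We must show that $\Fn=0$. Let $w\in\bigwedge^{\dim\Fn}\Fg^\nabla$ span $\det\Fn$, let $m$ be its weight, and let $E$ be the $G^\nabla$-subrepresentation generated by $w$. The line $Kw$ is $G$-stable, and $G^\nabla=(G^\nabla)^\circ L$. So $E$ is generated from $w$ by $\Fg^\nabla_{<0}$, and
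\[
E\;=\;Kw\oplus E_{<m}\,.
\]
We will show in Step~3 that $E_{<m}$ is $G^\nabla$-stable. By semi-simplicity it then has a $G^\nabla$-stable complement, which for weight reasons is $Kw$. So $\Fn$ is an ideal of $\Fg^\nabla$. Since $(G^\nabla)^\circ$ is reductive, this gives $\Fn=0$.

\medskip\noindent
{\bfseries Step 3.} Write $E=\omega(\CT)$ for an $F$-isocrystal $\CT$ on $U$, and $Kw=\omega(D)$ for a $\Phi$-stable line $D\subset\CT\otimes_A\CK$. Let $e$ be the projector of $\CT\otimes_A\CE$ onto $D_\CE$ along the part of slopes less than $m$. It is fixed by $\Phi$, and its kernel is stable under $\nabla$. So it is enough to show that $e\in\End_A(\CT)$.

Let $Q\subset\End_A(\CT)$ be the module of endomorphisms with image in $D$. It is saturated and $\Phi$-stable. The map $\phi\colon R\to R$ is flat, because it is flat modulo $\pi$. So $\phi^*Q$ is again saturated, and $\phi^*Q\to Q$ is an isomorphism. Hence the non-zero ideal $J=\Tr(Q)\subset A$ satisfies $\phi(J)A=J$.

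We claim that $J=A$. Put $J_0=J\cap R$. By flatness $R/\phi(J_0)R$ has no $\pi$-torsion, so $\phi(J_0)R=J_0$. The image of $J_0$ in the noetherian domain $R_0$ is thus a non-zero ideal generated by the $q$-th powers of its elements. It equals its own square, so it is the unit ideal. As $R$ is $\pi$-adically complete, the claim follows.

Choose $t\in Q$ of trace $1$. Then $t-e$ has image in $D_\CE$ and trace zero, so it kills $D_\CE$. The endomorphisms with these two properties form a Frobenius module over $\CE$ whose slopes are positive. Therefore $\Phi^j(t)-e=\Phi^j(t-e)$ tends to zero. All $\Phi^j(t)$ lie in $\End_A(\CT)$, which is closed in $\End_A(\CT)\otimes_A\CE$ because $A$ is closed in $\CE$. So $e\in\End_A(\CT)$.
\end{proof}

\end{document}
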